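\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}%
  {\z@}{-3.25ex plus -1ex minus-.2ex}{-1em}{\bfseries}}
\makeatother

\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\vac}{\mathbf{1}}
\DeclareMathOperator{\Ha}{Ha}
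\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\disc}{disc}

\title{Existence of admissible indigenous bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every hyperbolic curve in odd characteristic $p$ carries a
nilpotent admissible indigenous bundle. The bundle can be chosen so that its
multiplicity in the scheme of nilpotent indigenous bundles is prime to $p$. As an
application, every hyperbolic curve in characteristic three is hyperbolically
ordinary, which answers a question of Mochizuki for $p=3$. The proof rests on an
analogue modulo $p$ of the Eichler--Selberg trace formula.

\vspace{1ex}
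\noindent{\sl Mathematics Subject Classification} (2020): Primary 14H25, 14H60, 14G17.
\end{abstract}

\section{Introduction}

This paper is concerned with the existence of indigenous bundles with nilpotent
$p$-curvature on a given curve. Let $X$ be a smooth projective curve of genus $g$
over an algebraically closed field $k$ of characteristic $p>2$, and let
$D\subset X$ be a set of $r$ points, with $2g-2+r>0$. The nilpotent indigenous
bundles on $(X,D)$ form a finite scheme of length $p^{3g-3+r}$
(\cite{Mo1}, Theorem II.2.3). We write $m(\E)$ for its length at a point $\E$. The
bundle $\E$ is {\sl admissible} if its $p$-curvature vanishes nowhere, and
{\sl ordinary} if moreover $m(\E)=1$. An admissible bundle is the reduction modulo
$p$ of what should be a $p$-adic Fuchsian uniformization. It determines a lifting of
the curve modulo $p^2$. An ordinary bundle determines a canonical lifting to
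characteristic zero.

A curve which carries an ordinary bundle is called {\sl hyperbolically ordinary}.
Mochizuki proves that the generic curve has this property, and asks whether all
curves do (\cite{Mo2}, Introduction, \S2.1). Bouw and Wewers \cite{BW} identify
active nilpotent indigenous bundles with deformation data, and treat the type
$(g,r)=(0,4)$. For $p=3$, Hoshi describes admissible bundles by means of the Cartier
operator, and answers the question for projective curves of genus two \cite{Ho1} and
for hyperelliptic curves of genus at most five \cite{Ho2}. For an arbitrary curve,
even the existence of an admissible bundle was not known. The difficulty is that the
$p$-curvature may acquire zeros under specialization.

We show that {\sl every $(X,D)$ carries a nilpotent admissible indigenous bundle
$\E$ with $m(\E)$ prime to $p$} (Theorem \ref{main}). There is no restriction on
$g$, $r$ or the odd prime $p$. In the language of \cite{BW}, every marked curve
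carries a deformation datum of signature $(0,\ldots,0)$. Lan, Sheng, Yang and Zuo
formulate this existence problem, for even $r$, as the periodicity of the
uniformizing Higgs bundle with respect to some lifting modulo $p^2$, and solve it for
generic curves (\cite{LSYZ}, Theorem 2.1). For $p=3$ the integer $m(\E)$ is a power
of $3$. Hence {\sl every hyperbolic curve in characteristic three is hyperbolically
ordinary} (Corollary \ref{three}). For $p\geq5$ we do not obtain $m(\E)=1$, and
Mochizuki's question remains open.

The main tool is a trace formula (Theorem \ref{TF}). Let $N$ be a line bundle of
large degree. For $\varphi\in H^0(X,N^2)$, let $\Ha(\varphi)$ be the Hasse invariant
of the Prym variety of $w^2=\varphi$, multiplied by
$\prod_{x\in D}\varphi(x)^{(p-1)/2}$. For $f\in H^0(X,N^2)$, let $R_\E(f)$ be the
suitably normalized product of the values of $f$ at the supersingular points of
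$\E$. Then, for a constant $c\neq0$,
\[
  \sum_{\E\ \text{admissible}} m(\E)\,R_\E(f)\;\equiv\;
  c\int_{H^0(X,N)}\Ha(t^2-f)\,\dd t .
\]
The integral denotes the coefficient of $\prod t_i^{p-1}$, and the congruence is
modulo the $p$th powers of the coordinates of $f$. We have to show that the right
hand side is not always zero.

In \S\ref{cartiersec} we add auxiliary singular points to $(X,D)$. If there are
many of them and they are general, the existence problem has only simple solutions.
In \S\S\ref{intsec}--\ref{tracesec} we prove the trace formula, with and without
these points, using Hecke operators on the moduli stack of rank two bundles. The
formula with auxiliary points shows that $\Ha\not\equiv0$. In \S\ref{mainsec} we
remove the auxiliary points. The traces are the Fourier coefficients of a section of
a line bundle on the moduli stack. This section is the product of a power of a theta
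function and a section with Fourier coefficients $\Ha$. Both factors are nonzero and
the stack is irreducible, so the product is nonzero.

Several steps have models in characteristic zero. Our Hecke operators and their
differential equation imitate those of Etingof, Frenkel and Kazhdan \cite{EFK}, with
the Cartier operator in place of integration. The symmetric kernel in \S\ref{mainsec}
is a multiplication kernel in the sense of Kontsevich and Odesskii \cite{KO}. The
factorization imitates the relation between the Eichler--Selberg formula and the
product of a theta series with an Eisenstein series of half-integral weight, see
Zagier \cite{Za}.

\section{Admissible bundles and the Cartier operator}\label{cartiersec}

\subsection{}
We keep $k$ and $(X,D)$ as in the introduction, and put
\[
  b=(p-1)/2,\qquad \Omega=\omega_X(D),\qquad \chi=\deg\Omega=2g-2+r .
\]
The letter $c$ stands for a nonzero constant, which may change from line to line.

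Indigenous bundles are understood in the sense of \cite{Mo1}, so their monodromy
along $D$ is logarithmic. In a local coordinate $x$, such a bundle is an equation
$s''=qs$ for forms $s\,(\dd x)^b$ of weight $b\equiv-1/2$. The function $q$ is regular
off $D$, and $q=-1/(4x^2)+O(1/x)$ at a point of $D$.

The line bundle $\T=\Omega^{-p}$ has a canonical connection $\dd$. We regard sections
of $\Omega^{1-p}=\T\otimes\Omega$ as differential forms with values in $\T$. For
$\eta=v\,(\dd x)^{1-p}$ we set $C(\eta)=-\partial_x^{p-1}v$. This is the relative
Cartier operator. It is $k$-linear and maps $\Omega^{1-p}$ onto the structure sheaf of
the Frobenius twist $X'$, with kernel $\dd\T$. If $\eta$ has a pole of order at most
$p$ at $x\notin D$, then $C(\eta)$ is regular at $x$ if and only if $\Res_x\eta=0$.

The following lemma is a case of the correspondence of \cite{BW}, \S4, over an Artin
ring.

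\begin{lem}\label{dict}
Let $R$ be a local Artin $k$-algebra. Nilpotent admissible indigenous bundles on
$(X,D)_R$ correspond bijectively to pairs $(z,\eta)$, where $z\subset(X-D)_R$ is a
divisor which is finite \'etale over $R$, and $\eta$ is a generator of
$\Omega^{1-p}(2z)$ with $C(\eta)=1$.
\end{lem}

\begin{proof}
The kernel of the $p$-curvature of such a bundle is a horizontal line subbundle with
$p$-curvature zero. Locally on $X-D$ it is generated by a solution $s$ such that $s$
and $s'$ have no common zero. Where $s$ is invertible, the connection has the matrix
$\left(\begin{smallmatrix}0&s^{-2}\\0&0\end{smallmatrix}\right)$ in a suitable
unimodular basis. So the $p$-curvature is $\partial^{p-1}(s^{-2})$ times a nowhere
vanishing endomorphism, and $\partial^{p-1}(s^{-2})$ is a unit. Put $z=\dv s$ and
$\eta=-s^{-2}(\dd x)^{1-p}/\partial^{p-1}(s^{-2})$. Up to sign, $1/\eta$ is the
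component of the $p$-curvature which maps the Hodge subbundle to the quotient. Hence
it is globally defined. It is invertible along $D$, because the residue is nilpotent
and the Kodaira--Spencer map is an isomorphism.

Conversely, write $\eta=s^{-2}(\dd x)^{1-p}$ \'etale locally, and put $q=s''/s$. This
is regular along $z$ since $\eta$ has no residues, and it has the required poles along
$D$. The above computation shows that the $p$-curvature is nilpotent and nowhere zero.
The two constructions are mutually inverse.
\end{proof}

The divisor $z$ has degree $b\chi$. It is the divisor of supersingular points. The next
lemma uses the description by Cartier eigenforms which is due to Hoshi \cite{Ho1}.

\begin{lem}\label{power}
If $p=3$ and $\E$ is admissible, then $m(\E)$ is a power of $3$.
\end{lem}

\begin{proof}
We have $1/\eta=s^2$, with $s\in H^0(\Omega\otimes L)$ and $L^2\cong\OO_X$. The bundle
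$L$ with this trivialization has no deformations. The condition $C(\eta)=1$ reads
$-s''=s^3$, which is additive in $s$. Hence the local ring at $\E$ is a local ring of
a finite subgroup scheme of a vector group.
\end{proof}

\subsection{}
We now allow $\eta$ to have zeros. Put $d_1=p\chi+2g-2$. For an effective divisor $z$
on $X-D$ with multiplicities less than $p$, let
$\mathcal A_z=\Omega^{1-p}+\dd(\T(z))$. There is an exact sequence
\[
  0\to\dd(\T(z))\to\mathcal A_z\stackrel{C}{\to}\OO_{X'}\to0 .
\]
The horizontal sections of $\T(z)$ form a line bundle of degree $-\chi$ on $X'$. If
$d=\deg z>d_1$, then $H^1(\T(z))=0$. So the sections $\eta$ of $\mathcal A_z$ with
$C(\eta)=1$ form an affine space of dimension $d-(p-1)\chi$.

For $d>d_1$, let $V_d$ be the variety of such pairs $(z,\eta)$ with $z$ reduced. It is
smooth and irreducible of dimension
\[
  \nu=2d-(p-1)\chi .
\]
Equivalently, $\eta$ is a section of $\Omega^{1-p}(2z)$ with $C(\eta)=1$. Such a
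section does not vanish on $D$. Its divisor of zeros defines a morphism
\[
  \pi:V_d\to\Sym^\nu(X-D),\qquad (z,\eta)\mapsto\dv\eta+2z .
\]
The construction also works for families of marked curves.

\begin{lem}\label{fibres}
Let $d>d_1$.
\begin{enumerate}
\item[(i)] Let $(z,\eta)$ correspond to an admissible bundle $\E$. Let $Y'$ be a reduced
divisor of degree $\nu/2$, disjoint from $z$ and $D$. Then $(z+Y',\eta)$ is an isolated
point of $\pi^{-1}(2Y')$, of length $m(\E)$.
\item[(ii)] Let $Y$ be a general divisor of degree $\nu$. Suppose that $C(\eta)=1$ and
$\dv\eta=Y-2z$, where $z$ is effective and disjoint from $D$, has multiplicity $0$ or
$2$ at the points of $Y$, and is reduced elsewhere. Then $z$ is reduced.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Consider a deformation within the fiber. Near a point of $Y'$ it has the form
$u(x)\,x^2(x-\epsilon)^{-2}\dd x$, with $u$ a unit and $\epsilon$ nilpotent. The residue
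is $\epsilon$ times a unit, so $\epsilon=0$. Now apply Lemma \ref{dict}.

(ii) The form $\eta$ has no residues, so it is a section of $\mathcal A_z$. If $z$ has
$j$ double points, then $(z,\eta)$ depends on $\nu-j$ parameters. Hence $j=0$.
\end{proof}

\begin{prop}\label{etale}
For all sufficiently large $d$, the map $\pi$ is generically \'etale.
\end{prop}

\begin{proof}
A first order deformation of $(z,\eta)$ within a fiber of $\pi$ multiplies $\eta$ by
$1+\epsilon\phi$. This identifies the kernel of the tangent map with
\[
  U(z,\eta)=\{\,\phi\in H^0(\OO(z))\mid C(\phi\eta)=0\,\}.
\]
Let $\delta_d$ be the minimum of its dimension on $V_d$. Suppose that $d>d_1+3$, and let
$(z,\eta)$ be general. The sections of $\T(z)$ separate $2$-jets. Therefore $\eta$ has a
double pole at every point of $z$, and $Y=\pi(z,\eta)$ is reduced. For
$y\notin z\cup Y\cup D$ we have $U(z+y,\eta)=U(z,\eta)$, because a pole of $\phi$ at $y$
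would give $\phi\eta$ a residue. So $\delta_{d+1}\le\delta_d$. It suffices to derive a
contradiction from $\delta_{d+1}=\delta_d>0$.

Choose $0\neq\phi\in U(z,\eta)$, and put $G=\dd\phi/\eta$. This is a rational section of
$\Omega^p$. At a point of $z$ write $\eta=(ax^{-2}+a_0+\cdots)\dd x$ and
$\phi=\alpha x^{-1}+\alpha_0+\alpha_1x+\cdots$, in a horizontal frame. The residue
$a\alpha_1+a_0\alpha$ of $\phi\eta$ is zero. It follows that
\begin{equation}\label{Gflat}
  G=-\alpha/a+O(x^3).
\end{equation}

Let $\zeta$ be a section of $\dd(\T(z+y))$. The rank of the map
$\phi_1\mapsto C(\phi_1(\eta+t\zeta))$ on $H^0(\OO(z+y))$ is maximal at $t=0$. Hence there
is a $\phi_1$ with $C(\phi\zeta+\phi_1\eta)=0$. We apply the residue theorem to
$\phi_1\dd\phi=G\phi_1\eta$. Using \eqref{Gflat}, we get
\[
  \sum_{x\in z}G(x)\Res_x(\phi\zeta)+G(y)\Res_y(\phi\zeta)=0 .
\]
Let $y$ tend to a point of $Y$. We can choose $\zeta$ depending regularly on $y$, with
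polar part $(x-y)^{-2}\dd x$ at $y$. Then the sum over $z$ remains regular, and the last
term is $G(y)\phi'(y)$. So $(\dd\phi)^2/\eta$ is regular along $Y$. Since $Y$ is reduced,
$G$ is regular along $Y$, and hence everywhere.

By \eqref{Gflat}, the section $\dd G$ of $\Omega^p\otimes\omega_X$ has at least $d>d_1$
zeros. So $G$ is horizontal, and the exactness of $G\eta$ gives $G=G\,C(\eta)=0$. Thus
$\dd\phi=0$. As $\phi$ has at most simple poles, it is constant. But then
$\phi=C(\phi\eta)=0$, a contradiction.
\end{proof}

\section{Integration in characteristic $p$}\label{intsec}

\subsection{}\label{intrules}
Let $Z\to S$ be smooth, with relative coordinates $x_1,\ldots,x_e$. For a section
$\sigma=u\,(\dd x_1\wedge\cdots\wedge\dd x_e)^{1-p}$ of $K_{Z/S}^{1-p}$, put
\[
  \int_{Z/S}\sigma=(-1)^e\,\partial_1^{p-1}\cdots\partial_e^{p-1}u .
\]
This function on $Z$ does not depend on the coordinates, since it is given by the Cartier
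operator (\cite{BK}, \S1.3). The definition is \'etale local, so it applies to
Deligne--Mumford stacks. We use the following properties.
\begin{itemize}
\item If the fibers are proper and connected, the integral is a function on $S$. It can
be computed at any point of a fiber. In particular, it is zero if at some point $u$ lies
in the ideal $\mathfrak m^{[p]}$ generated by the $p$th powers of the local parameters.
\item Whenever the inner integral is a function on $S$, we have
$\int_{Z/T}=\int_{S/T}\int_{Z/S}$.
\item If $\alpha$ is an invariant top form on an abelian variety, then $\int\alpha^{1-p}$
is the Hasse invariant, i.e.\ the determinant of the $p$th power map on the Lie algebra.
\end{itemize}

Let $W$ be a vector space with coordinates $w_1,\ldots,w_e$. For a polynomial $P$ on $W$ we
let $\int_WP\,\dd w$ be the coefficient of $(w_1\cdots w_e)^{p-1}$. If $P$ is homogeneous
of degree $e(p-1)$, this agrees with the above integral over $W$, and also with the
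integral over $\PP(W)$. We write $P\equiv0$ if $P\in(w_1^p,\ldots,w_e^p)$. This holds if and
only if $\int PQ\,\dd w=0$ for all $Q$.

A polynomial $\Delta$ on $W^*$ is a differential operator on $W$ with constant
coefficients. If $\Delta$ and $P$ are homogeneous of the same degree, we put
$\langle\Delta,P\rangle=\Delta(\partial)P$. This pairing is perfect on classes modulo
$\equiv$. The following Gauss sum is a symmetric version of a determinant identity of
Glynn \cite{Gl}.

\begin{lem}\label{gauss}
Let $Q:W\to W_1$ be a quadratic map, and put $\Delta(\xi)=\disc(\xi\circ Q)$ for
$\xi\in W_1^*$. For all homogeneous $P$ of degree $eb$ on $W_1$ we have
\[
  \langle\Delta^b,P\rangle=c\int_WP(Q(w))\,\dd w,
\]
where $c$ depends only on $e=\dim W$.
\end{lem}

\begin{proof}
We may assume that $Q$ is universal, so that $\xi$ is a symmetric matrix. The integral
vanishes for $P\equiv0$. So it equals $\langle\Gamma,P\rangle$ for a polynomial $\Gamma(\xi)$
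of weight $(p-1,\ldots,p-1)$, which is invariant under ${\rm SL}(W)$ modulo $\equiv$. A root
subgroup moves $\Gamma$ into the sum of the weight spaces $(p-1+a,p-1-a,p-1,\ldots,p-1)$ with
$0\le a<p$, up to permutation. No monomial of such a weight has an exponent $\geq p$. Hence
$\Gamma$ is invariant as a polynomial, and is a multiple of $\Delta^b$. Taking
$P(Q(w))=\prod(w_i^2)^b$ shows that $\Gamma\neq0$.
\end{proof}

\subsection{}
From now on, a {\sl bundle} is a vector bundle $F$ of rank two on $X$, together with a line
$F^1_x\subset F_x$ for each $x\in D$. Homomorphisms are required to respect these lines. We
write $\ad F$ for the sheaf of endomorphisms of trace zero. Let $\B=\B_\Lambda$ be the stack
of bundles with determinant $\Lambda$. It is smooth and irreducible of dimension $3g-3+r$,
with canonical bundle $K=\det R\Gamma(\ad F)$. We put
\[
  \LL=K^{-b},\qquad\text{so that}\qquad\LL^2=K^{1-p}.
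\]

We recall some standard facts. Regular functions on $\B$ are constant, and the sections of a
vector bundle on $\B$ form a finite dimensional space. (Forget the lines, and restrict to the
semistable locus, or to the open point if $g=0$.) In families with fixed determinants,
$\det R\Gamma(F\otimes F')$ is isomorphic to
$\det R\Gamma(F)^{{\rm rk}\,F'}\otimes\det R\Gamma(F')^{{\rm rk}\,F}$, see \cite{De},
\cite{Fa}. Taking the lines into account, one gets
\begin{equation}\label{dets}
  \det R\Gamma(\mathcal{H}om(F',F))^2\cong K\boxtimes K,\qquad
  \det R\Gamma(\ad F\otimes N)\cong K
\end{equation}
for every line bundle $N$ on $X$. There is a quasi-compact open substack of $\B$ whose
complement has codimension at least two. Therefore, to construct a section on $\B$, we may
assume that the $H^1$ of a twist by $N$ vanishes, provided $\deg N$ is large.

The open substack $\B^s$ where $H^0(\ad F)=0$ is a Deligne--Mumford stack. Decomposable
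bundles form a substack of dimension $g-1$, and those with a nonzero nilpotent endomorphism
form a smaller one. So the complement of $\B^s$ has codimension at least $\chi$. If $\chi=1$,
then $\B^s$ contains a dense proper substack, with coarse space a point or $\PP^1$. In all
cases regular functions on $\B^s$ are constant. Integration over $\B^s$ thus defines a linear
form
\[
  \tau:H^0(\B,\LL^2)\to k .
\]

\section{Hecke operators}\label{heckesec}

\subsection{}
Let $Y=\sum\lambda_y\,y$ be a divisor on $X-D$ of even degree $\nu$, with
$0\le\lambda_y\le2$. Put $d=b\chi+\nu/2$. Let $\V$ be the vector bundle on $\B$ with fibers
$\bigotimes_y\Sym^{\lambda_y}F_y$, and let
\[
  H=H_\Lambda=H^0(\B_\Lambda,\LL\otimes\V).
\]
For $y\notin D$ and $\ell\in\PP(F_y)$, let $F_\ell\subset F$ be the sheaf of sections whose
value at $y$ lies in $\ell$. The quotients of $\ad F$ and $\ad F_\ell$ by their intersection
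are $\Hom(\ell,F_y/\ell)$ and $\Hom(F_y/\ell,\ell)\otimes\Omega_y^{-1}$. This gives a canonical
isomorphism
\begin{equation}\label{heckeiso}
  \LL_{F_\ell}\cong\LL_F\otimes K_{\PP(F_y)}^{1-p}\otimes\Omega_y^b .
\end{equation}
Using the natural map $\V_{F_\ell}\to\V_F$, we define
\[
  T_y:H_{\Lambda(-y)}\to H_\Lambda\otimes\Omega_y^b,\qquad
  T_y\psi(F)=\int_{\PP(F_y)}\psi(F_\ell).
\]
For $x\in D$ we may forget the line $F_x^1$, and let $\psi$ take values in
$\Sym^{p-1}F_x\otimes(\det F_x)^{-b}$ instead. In this description $T_y$ extends regularly to
$y=x$. The determinant accounts for the twist by $bD$ in $\Omega^b$.

The operators $T_y$ commute, since we may interchange the order of integration. If $Y=0$ and
$y\notin D$, then $T_y$ is self-adjoint with respect to $\tau$, up to a nonzero constant and
the twist by $\OO(y)$. Indeed, the stack of pairs $F_\ell\subset F$ is a $\PP^1$-bundle over both
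moduli stacks, and we can integrate $\psi(F_\ell)\psi'(F)$ over it in two ways.

\begin{lem}\label{AL}
For $x\in D$, the operator $T_x$ is injective.
\end{lem}

\begin{proof}
The map $(F_\ell)_x\to F_x$ has image $\ell$. Let $\ell'$ be its kernel. The integrand
defining $T_x\psi(F)$ is $\phi(\ell)\,\ell^{p-1}$, where $\phi(\ell)=\psi(F_\ell,\ell')$ is a
form of degree $p-1$ in $\ell$. The map $\phi\mapsto\int\phi(\ell)\ell^{p-1}$ is bijective,
since all $\binom{p-1}{i}$ are nonzero. Finally, every bundle with a line at $x$ is of the form
$(F_\ell,\ell')$.
\end{proof}

For a section $f$ of a line bundle $M$, with zeros $y_i$, we put $T_f=\prod T_{y_i}$. We use
$f$ to identify $\Lambda(-\dv f)$ with $\Lambda M^{-1}$. The product is symmetric in the $y_i$,
and $T_f:H_{\Lambda M^{-1}}\to H_\Lambda$ is a homogeneous polynomial in $f$ of degree $d$. Here
$b\chi$ comes from $\bigotimes\Omega^b_{y_i}$ and $\nu/2$ from the action of scalars on $\V$. We
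tacitly trivialize lines which depend only on $M$ and $Y$. If $M=N^2$, then the twist by $N$
turns $T_f$ into an endomorphism of $H$. These endomorphisms commute, and $T_{ff'}=T_fT_{f'}$.

In particular, $y\mapsto T_y^2$ is a section of $\End(H)\otimes\Omega^{p-1}(Y)$. On a joint
eigenvector it acts by a section $h$ of $\Omega^{p-1}(Y)$, which we call the {\sl eigenvalue}.
Write $\Nm_f(h)=\prod h(y_i)$. If $T_f$ acts by $R(f)$, then $R(f)^2=\Nm_f(h)$, and
$R(t^2)=\Nm_t(h)$ for $t\in H^0(N)$. For an effective divisor $z$, put
\[
  \rho_z(f)=\prod_{x\in z}f(x),
\]
with multiplicities. By Weil reciprocity, $\Nm_f(h)$ is proportional to $\rho_{\dv h}(f)$. So if
$h\ne0$, then its divisor is of the form $2z$, and $R$ is the unique multiple $R_h$ of $\rho_z$
such that $R_h(t^2)=\Nm_t(h)$. We put $R_0=0$.

\subsection{}
We now show that the eigenvalues solve the equations of \S\ref{cartiersec}.

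\begin{prop}\label{eigen}
There is a constant $\gamma$, depending only on $p$, such that every eigenvalue $h\neq0$, with
divisor $2z$, has the following properties.
\begin{enumerate}
\item[(i)] The divisor $z$ is disjoint from $D$.
\item[(ii)] Its multiplicity at $y\notin D$ is congruent to $0$ or $\lambda_y+1$ modulo $p$.
\item[(iii)] We have $C(\gamma/h)=1$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (i) follows from Lemma \ref{AL}. For the rest, fix an eigenvector $\psi$, a point
$y_0\notin D\cup Y\cup z$, and a formal coordinate $x$ at $y_0$.

If $F$ is trivialized over $k[[x]]$, its modifications at $y_0$ up to twist are parametrized by
the affine Grassmannian of ${\rm PGL}_2$. The bundle $\LL$ pulls back to a fixed line bundle on
it. Let $\mathbb V$ be the space of linear forms on the sections of this line bundle which factor
through a subscheme of finite type. A vector $u\in\mathbb V$ turns $\psi$ into a function $u\psi$
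of $F$ and its trivialization. The group ${\rm PGL}_2(k[[x]])$ and the coordinate changes act on
$\mathbb V$. So does the affine Lie algebra $\widehat{\mathfrak{sl}}_2$, with level $2p-2=-2$,
and $(au)\psi=a(u\psi)$ for its elements $a$. We write $\se_j,\sff_j,\sh_j$ for the standard
generators multiplied by $x^j$, and $\vac\in\mathbb V$ for evaluation at the base point.

Let $S_j$ be the modes of the normally ordered field
$\frac14\sh\sh+\frac12(\se\sff+\sff\se)$. At level $-2$ they commute with the affine algebra,
and the monomials in the $S_j$ applied to $\vac$ are invariant under ${\rm PGL}_2(k[[x]])$
(\cite{Fr}, Chapter 3). These are identities over $\mathbb Z[1/2]$, so they hold over $k$.

Let $v\in\mathbb V$ be evaluation at the point $x^{-\sh/2}$ of the line $\PP(F_{y_0})$. It is
killed by $\se_j$ for $j\geq-1$, and by $\sff_j$ and $\sh_j$ for $j\geq1$. Moreover,
$\sh_0v=-2v$. The operator $T_{y_0}$ is given by $\bt=-\sff_0^{p-1}v$. Let $\partial$ be the
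derivative of the translation $x\mapsto x-y$. Then $\partial v=\frac12\sh_{-1}v$, and so
$\partial^2v=(\frac14\sh_{-1}^2+\frac12\sh_{-2})v$. On the other hand,
\[
  S_{-2}v=\bigl(\tfrac14\sh_{-1}^2-\tfrac12\sh_{-2}+\se_{-2}\sff_0\bigr)v
         =\partial^2v+\sff_0\se_{-2}v .
\]
Both $S_{-2}$ and $\partial$ commute with $\sff_0$, and $\sff_0^p=0$. Hence
$\partial^2\bt=S_{-2}\bt$. Translating by a formal parameter $y$, we obtain
\begin{equation}\label{BPZ}
  \partial_y^2\,T(y)=S(y)\,T(y),\qquad S(y)=\sum_{j\ge0}y^jS_{-2-j}\vac .
\end{equation}
Here $T(y)$ is the Hecke operator at $x=y$, acting on $H_\Lambda\oplus H_{\Lambda(y_0)}$. The
determinants are adjusted by $\OO(y_0)$ and by the square root of $\OO(y-y_0)$ with transition
function $(1-y/x)^{1/2}$.

Write $h=s^2(\dd x)^{p-1}$. All products $T(y)T(y')$ act on $\psi$ by scalars. Therefore
$\psi'=T(0)\psi/s(0)$ satisfies $T(y)\psi=s(y)\psi'$ and $T(y)\psi'=s(y)\psi$. By \eqref{BPZ},
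\begin{equation}\label{oper}
  S(y)\psi=q(y)\psi,\qquad q=s''/s .
\end{equation}

We prove (ii). Take an \'etale coordinate $x$ near an arbitrary point $x_0\notin D$, and put
$\lambda=\lambda_{x_0}$. Then \eqref{oper} is an identity of rational functions of $y$. The
value $S(y)\psi(F)$ is obtained by differentiating $\psi$ along the regluings of $F$ by
$(1+\epsilon a/(x-y))(1+\epsilon'a'/(x-y))$, with $a,a'\in\mathfrak{sl}_2$. The reglued bundles
depend regularly on $y$. Their fibers at $x_0$ are identified with $F_{x_0}$ by the value of this
matrix at $x_0$. So $S(y)\psi$ has at most a double pole at $y=x_0$. Its leading coefficient is
given by the Casimir operator on $\Sym^\lambda F_{x_0}$, which is $\lambda(\lambda+2)/4$. If $z$
has multiplicity $u$ at $x_0$, then $s$ has order $u-\lambda/2$. Comparing with $q=s''/s$ gives
$u(u-\lambda-1)=0$ in $k$.

We prove (iii). In $T_{y_0}^2$, the second line of integration passes through the base point.
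Computing the integral there shows that $T_{y_0}^2$ is given by a multiple of
$\sff_0^{p-1}\se_{-1}^{p-1}\vac$. This vector is invariant under ${\rm PGL}_2(k[[x]])$, and has
weight $p-1$ for the scaling of $x$. In weights less than $p$, the vacuum module of the affine
algebra embeds into $\mathbb V$. The associated graded of the vacuum module is the ring of
polynomial functions on $\mathfrak{sl}_2[[x]]$. The conjugates of the matrices
$\left(\begin{smallmatrix}0&*\\1&0\end{smallmatrix}\right)$ are dense. So an invariant function is
a polynomial in the coefficients of the determinant, which are the symbols of the $S_{-2-j}\vac$
up to sign. By induction on the degree of the symbol, $T_{y_0}^2$ is a universal polynomial of
weight $p-1$ in $S_{-2},\ldots,S_{1-p}$. Let $-\gamma$ be the coefficient of $S_{1-p}$.

By integrating the first $p-1$ terms of $1/h$, we find a coordinate in which
$s^{-2}=1+ax^{p-1}+O(x^p)$. Then $q=-ax^{p-3}+O(x^{p-2})$. By \eqref{oper} we get
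$\psi=T_{y_0}^2\psi=\gamma a\,\psi$. Since $a$ is the value of $C(1/h)$ at $y_0$, this proves (iii).
\end{proof}

\section{The trace formula}\label{tracesec}

\subsection{}
We first write the Hecke operators as integral operators. Let $M=\Lambda\Lambda'^{-1}$ satisfy
$H^1(M)=0$ and $h^0(M)\geq2$. Let $\Y$ be the stack of injective homomorphisms $w:F'\to F$, with
$F'\in\B_{\Lambda'}$ and $F\in\B_\Lambda$, such that $w$ vanishes nowhere and
$w(F'_x)\not\subset F^1_x$ for $x\in D$. Then $F'$ is the kernel of a surjection from $F$ to a line
bundle on the divisor of $f=\det w$, and its lines are the preimages of those of $F$. So
$\Y\to\B_\Lambda\times(H^0(M)-0)$ is smooth and surjective. Its general fiber is a product of
projective lines.

Let $P$ be a homogeneous polynomial on $H^0(M)$ of degree $(p-1)h^0(M)-d$. On the open set where
$H^1(\mathcal{H}om(F',F))=0$ we define
\[
  \kappa_P(F,F')=\int_{\Hom(F',F)}P(\det w)\,w_*\,\dd w ,
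\]
where $w_*:\V_{F'}\to\V_F$ is induced by $w$. The integrand has degree $(p-1)\dim\Hom(F',F)$. By
\eqref{dets}, $\kappa_P$ is a section of $(\LL\otimes\V)\boxtimes(\LL\otimes\V^*)$.

\begin{lem}\label{kernel}
Suppose that $\kappa_P$ extends to $\B_\Lambda\times\B_{\Lambda'}$, and that
$H^1(\mathcal{H}om(F',F))=0$ at some point of $\Y$. Both conditions hold if $\deg M$ is large. Then
\[
  \int_{H^0(M)}P(f)\,T_f\psi(F)\,\dd f=c\,\tau\bigl(\kappa_P(F,\cdot)\,\psi\bigr),
\]
with $c$ independent of $P$, $\psi$ and $F$.
\end{lem}

\begin{proof}
The tangent space of $\Y/\B_\Lambda$ is the space of sections of
$\mathcal{H}om(F',F)/w\ad F'$, and this sheaf has no $H^1$. So $K_{\Y/\B_\Lambda}$ is
$K_{F'}\otimes\det R\Gamma(\mathcal{H}om(F',F))^{-1}$, and \eqref{dets} gives
$\LL_{F'}\cong\LL_F\otimes K_{\Y/\B_\Lambda}^{1-p}$. Iterating \eqref{heckeiso} gives a second such
isomorphism. It is defined on all of $\Y$, because $w$ identifies the quotients of $F'_x$ and $F_x$
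by the marked lines. The ratio of the two is a unit on $\Y$. It is constant on the general fiber, so
it comes from $\B_\Lambda\times(H^0(M)-0)$, and is constant. Both sides of the formula are now the
integral of $P(\det w)w_*\psi(F')$ over $\Y/\B_\Lambda$, computed by the projections to $H^0(M)$ and
to $\B_{\Lambda'}$.
\end{proof}

Let $N$ be a line bundle of positive degree. For $\varphi\in H^0(N^2)$, let $\Ha(\varphi)$ be the
determinant, in a fixed basis, of the $p$-linear map
\[
  H^1(N^{-1}(-D))\to H^1(N^{-1}(-D)),\qquad a\mapsto\varphi^ba^p .
\]
It is the product of $\prod_{x\in D}\varphi(x)^b$ and the analogous determinant on $H^1(N^{-1})$. The
latter is the Hasse invariant of the Prym variety of $w^2=\varphi$, if this curve is smooth.

\begin{lem}\label{SW}
Let $\deg N$ be large. For all homogeneous $P$ on $H^0(N^2)$ of degree $b\,h^0(\ad F\otimes N)$,
where $F$ is general, we have
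\[
  \tau\Bigl(\int_{H^0(\ad F\otimes N)}P(-\det\phi)\,\dd\phi\Bigr)
  =c\int_{H^0(N^2)}P(\varphi)\Ha(\varphi)\,\dd\varphi .
\]
\end{lem}

\begin{proof}
Let $\Z$ be the stack of pairs $(F,\phi)$ such that $\phi:F\to F\otimes N$ vanishes nowhere. Put
$\varphi=-\det\phi$, and let $\mu_x$ be the eigenvalue of $\phi(x)$ on $F_x^1$. The tuples
$(\varphi,\mu_x)$ with $\mu_x^2=\varphi(x)$ form an affine space $\mathbb A$. A point of $\Z$ above
such a tuple is a line bundle with given norm on the curve $w^2=\varphi$ (\cite{BNR}). Hence
$\Z\to\mathbb A$ is smooth, with constant relative tangent bundle $H^1(N^{-1})$. Its image contains
the locus where this curve is integral, whose complement has codimension at least two. The general
fiber is a torsor under the Prym variety, up to a $\mu_2$-gerbe.

This gives a nowhere vanishing top form on $\Z$, namely the product of
$\dd\varphi/\prod\mu_x$ and an invariant form on the fibers. The projection to $\B$ and \eqref{dets}
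give another one. Their ratio is a unit on $\mathbb A$, so it is constant. We integrate $P(\varphi)$
times the $(1-p)$th power of this form over $\Z$. The projection to $\B$ gives the left hand side.
The projection to $\mathbb A$ gives the right hand side, since $\mu_x^{p-1}=\varphi(x)^b$.
\end{proof}

Put $\sigma_0(y)=1$, $\sigma_1(y)=2t(y)$ and $\sigma_2(y)=4t(y)^2-f(y)$. So $\sigma_\lambda(y)$ is
the trace on $\Sym^\lambda$ of a matrix with trace $2t(y)$ and determinant $f(y)$.

\begin{prop}\label{geom}
If $\deg N$ exceeds a bound independent of $Y$, then
\[
  \Tr(T_f\,|\,H)\;\equiv\;c\int_{H^0(N)}\Ha(t^2-f)\prod_y\sigma_{\lambda_y}(y)\,\dd t .
\]
\end{prop}

\begin{proof}
By Lemma \ref{kernel}, the trace of $\int P(f)T_f\,\dd f$ is $c\,\tau(\Tr\kappa_P(F\otimes N,F))$.
Write $w:F\to F\otimes N$ as $t+\phi$, with $t$ scalar and $\phi$ of trace zero. Then
$\det w=t^2-\varphi$. By Lemma \ref{SW}, the trace equals
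\[
  c\iint P(t^2-\varphi)\Ha(\varphi)\prod_y\sigma_{\lambda_y}(y)\,\dd t\,\dd\varphi .
\]
The integrand is weighted homogeneous of the same degree as the monomial to be extracted. So this is
an integral in the invariant sense of \S\ref{intrules}, and we may substitute $f=t^2-\varphi$. As $P$
is arbitrary, the claim follows.
\end{proof}

\begin{rem}\label{unit}
Suppose that $(X,D,Y,N)$ is defined over a discrete valuation ring, with $(X,D)$ smooth over it, and
that all bases and trivializations are chosen over the ring. Then the constant $c$ for the generic
fiber is a unit. Indeed, the isomorphisms \eqref{dets} extend over the ring, because the special
fiber of $\B$ is smooth and irreducible. The constants in Lemmas \ref{kernel} and \ref{SW} are then
units on the models of $\Y$ and $\Z$, whose special fibers are not empty. They do not involve $Y$.
\end{rem}

\subsection{}
For any effective divisor $Y$ of even degree, put
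\[
  \Psi_Y(f)=\int_{H^0(N)}\Ha(t^2-f)\,\rho_Y(t)\,\dd t .
\]
This polynomial depends regularly on $(X,D,Y,N)$. We want to express it in terms of the fiber
$\pi^{-1}(Y)$.

If $z$ has a point of multiplicity at least $p$, then $\rho_z\equiv0$. On the other hand, consider a
linear combination of a bounded number of $\rho_z$ of degree $d$, and let $\deg N$ be large. Then
{\sl the coefficient of $\rho_z$ for reduced $z$ depends only on the class of the combination modulo
$\equiv$.} To see this, choose for each $x\in z$ a section of $N^2$ which is nonzero at $x$ and zero at
all other points involved. The product of the derivatives in these $d$ directions kills every term
except $\rho_z$.

\begin{lem}\label{nodal}
If $n$ is large, then $\Ha\not\equiv0$ for a general triple $(X,D,N)$ with $\deg N=n$.
\end{lem}

\begin{proof}
Consider first $\PP^1$ without marked points, and $\varphi=\sum_{j=0}^{2n}\varphi_jx^j$. Then
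$\Ha=\Ha_0$ is the determinant of the coefficients of $x^{pi-j}$ in $\varphi^b$, for $0<i,j<n$. Give
$\varphi_j$ the weight $j^2$. By convexity and the rearrangement inequality, the unique monomial of
least weight in $\Ha_0$ is $\prod_i\varphi_{2i}^b$. Similarly, the unique monomial of least weight in
the coefficient of $a^{(p-1)j}$ in $\varphi(a)^{p-1}$ is $\varphi_j^{p-1}$. Using distinct odd values of
$j$, we see that
\begin{equation}\label{P1}
  \Ha_0(\varphi)\prod_{a\in A}\varphi(a)^{p-1}\not\equiv0
\end{equation}
for a general set $A$ of $2g+r$ points.

Write $A=\{\alpha_1,\beta_1,\ldots,\alpha_g,\beta_g\}\cup D$, and glue $\alpha_i$ to $\beta_i$. The
definition of $\Ha$ makes sense for the resulting nodal curve. The space $H^0(N^2)$ is cut out by
equations $\varphi(\alpha_i)=c_i\varphi(\beta_i)$, where the $c_i\in k^\times$ depend on $N$ and can be
prescribed. Up to a constant, $\Ha$ is the restriction of
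$\Ha_0\prod\varphi(\beta_i)^b\prod_{x\in D}\varphi(x)^b$ to this subspace. By \eqref{P1}, the
restriction is $\not\equiv0$ when all $c_i=0$, and hence for general $c_i$. The condition is open, so
it persists in a smoothing of the curve.
\end{proof}

\begin{prop}\label{spectral}
There are arbitrarily large $d$ with the following property. Let $Y\in\Sym^\nu(X-D)$, and let $\deg N$
be large. Then $\Psi_Y$ is congruent to a linear combination of a bounded number of the $\rho_z$. If
$(z,\eta)$ is an isolated point of $\pi^{-1}(Y)$ of length $e$, then the term belonging to $z$ is
$c\,e\,R_{1/\eta}$, where $c\neq0$ does not depend on the point.
\end{prop}

\begin{proof}
Choose a family of marked curves over a smooth irreducible variety $S$, which contains $(X,D)$ and
dominates the moduli space. Take $\nu=(p-1)(n_0+1-g)$. Here $n_0$ is so large that Proposition
\ref{etale} applies to $X$, and that Proposition \ref{geom} and Lemma \ref{nodal} apply to the generic
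curve in degrees $\geq n_0$. The relative version $\pi_S$ of $\pi$ is a generically \'etale map between
smooth irreducible varieties. Let $(X^*,D^*,Y^*)$ be the generic point of its target, and let $\Pi$ be
the geometric generic fiber. It is reduced, and its points are Galois conjugate.

Form the space $H$ for $(X^*,D^*,Y^*)$ and $\Lambda=\OO$. We have $\Tr T_f=\sum_h\mu_hR_h(f)$, where
$\mu_h$ is the dimension of the generalized eigenspace. If $R_h\not\equiv0$, then $(z,\gamma/h)\in\Pi$,
by Proposition \ref{eigen} and Lemma \ref{fibres} (ii). Galois conjugate eigenvalues have the same
multiplicity. So there is an integer $\mu\geq0$, independent of $N$, such that
\begin{equation}\label{generic}
  \Psi_{Y^*}\equiv c\,\mu\sum_{(z^*,\eta^*)\in\Pi}R_{1/\eta^*} .
\end{equation}
Let $N$ be general of degree $n_0$. Then $\rho_{Y^*}(t)$ has degree $(p-1)h^0(N)$, and hence
$\Psi_{Y^*}(f)=\Ha(-f)\int\rho_{Y^*}(t)\,\dd t$. The last integral is nonzero, as one sees by
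specializing $Y^*$ to $p-1$ times a general divisor. By Lemma \ref{nodal}, $\Psi_{Y^*}\not\equiv0$.
Therefore $\mu$ is prime to $p$ (and $\gamma\neq0$).

Now let $N$ be a line bundle of large degree on $X$. We specialize \eqref{generic} to $(X,D,Y,N)$ along
a complete discrete valuation ring over which the points of $\Pi$ are rational. By Remark \ref{unit},
$c$ is a unit. Each section $1/\eta^*$ of $\Omega^{p-1}(Y^*)$ is integral. Otherwise $\eta^*$, and hence
$C(\eta^*)=1$, would vanish on the special fiber. So $R_{1/\eta^*}$ reduces to a multiple of
$\rho_{\bar z}$, where $\bar z$ is the limit of $z^*$. If this multiple is nonzero and $\bar z=z$, then
$\eta^*$ reduces to a multiple of $\eta$, and the condition $C=1$ forces equality. Finally, $\pi_S$ is
quasi-finite at $(z,\eta)$, and hence flat there. So exactly $e$ points of $\Pi$ specialize to
$(z,\eta)$.
\end{proof}

\begin{cor}\label{Hanonzero}
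For every $(X,D)$ and every $N$ of large degree, $\Ha\not\equiv0$.
\end{cor}

\begin{proof}
By Propositions \ref{etale} and \ref{spectral}, we have $\Psi_Y\not\equiv0$ for a general $Y$ of
suitable degree. If $\Ha\equiv0$, then $\Ha(t^2-f)$ lies in the ideal generated by the $p$th powers of
the coordinates of $t$ and $f$. This would imply $\Psi_Y\equiv0$.
\end{proof}

For an admissible bundle $\E$ corresponding to $(z,\eta)$, we put $R_\E=R_{1/\eta}$.

\begin{thm}\label{TF}
For every $N$ of large degree there is a constant $c\neq0$ such that
\[
  \sum_{\E\ \text{\rm admissible}}m(\E)\,R_\E(f)\;\equiv\;
  c\int_{H^0(N)}\Ha(t^2-f)\,\dd t .
\]
\end{thm}

\begin{proof}
The integral is $\Psi_0$. By Propositions \ref{geom} and \ref{eigen} and Lemma \ref{dict}, it is
congruent to a linear combination of the $R_\E$. To find the coefficients, choose $d$ as in Proposition
\ref{spectral}, and a general reduced divisor $Y'$ of degree $\nu/2$. Since
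$4t(y)^2=\sigma_2(y)+f(y)$, we have
\[
  \Psi_{2Y'}=c\sum_{I\subset Y'}\rho_{Y'-I}(f)\int\Ha(t^2-f)\prod_{y\in I}\sigma_2(y)\,\dd t .
\]
Apply Propositions \ref{geom} and \ref{eigen} with $Y=2I$. They show that the term indexed by $I$
involves only divisors whose multiplicity at the points of $I$ is congruent to $0$ or $3$, and so is
not $1$. Let $z$ be the supersingular divisor of $\E$. Then only $I=\emptyset$ contributes to the
coefficient of $\rho_{z+Y'}$. By Proposition \ref{spectral} and Lemma \ref{fibres} (i), the term of
$\Psi_{2Y'}$ belonging to $z+Y'$ is $c\,m(\E)R_\E\,\rho_{Y'}$, with $c$ independent of $\E$.
\end{proof}

\begin{exa}
Let $p=3$, $X=\PP^1$ and $D=\{0,1,\infty\}$. The formula already holds for $N=\OO(1)$. Here
$\Ha(\varphi)=\varphi(0)\varphi(1)\varphi(\infty)$, and
\[
  \int\Ha(t^2-f)\,\dd t=-f(0)-f(1)-f(\infty)=f(-1).
\]
The point $-1$ is the supersingular parameter of the Legendre family.
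\end{exa}

\section{Existence of admissible bundles}\label{mainsec}

\subsection{}
In this section we deduce from Corollary \ref{Hanonzero} that $\Psi_0$ is not always $\equiv0$. We take
$Y=0$ throughout.

For three bundles $E_1,E_2,E_3$, with determinants $\Lambda_i$, let
$W\subset E_1\otimes E_2\otimes E_3$ be the sheaf of sections whose value at each point of $D$ lies in
\[
  E_1^1\otimes E_2^1\otimes E_3+E_1^1\otimes E_2\otimes E_3^1+E_1\otimes E_2^1\otimes E_3^1 .
\]
This subspace is Lagrangian. So $W$ has a perfect alternating form with values in
$\Lambda_1\Lambda_2\Lambda_3(-D)$. Suppose that $\Lambda_1\Lambda_2\Lambda_3=\Omega$. Then $W$ has Euler
characteristic zero, and $\det R\Gamma(W)^{-1}$ has a canonical section $\Theta$. As in \eqref{dets},
$\det R\Gamma(W)\cong K\boxtimes K\boxtimes K$. Hence $\Theta^b$ is a section of
$\LL\boxtimes\LL\boxtimes\LL$. It satisfies an analogue of Eichler's commutation relation.

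\begin{lem}\label{eichler}
Let $y\notin D$. Applying $T_y$ to $\Theta^b$ in any one of the three variables gives the same section,
up to a nonzero constant.
\end{lem}

\begin{proof}
By symmetry it suffices to compare the last two variables. Let $\Lambda_1\Lambda_2\Lambda_3=\Omega(y)$.
If $H^1(W)\neq0$, both results are zero. Otherwise $H^0(W)$ embeds as a Lagrangian subspace into $W_y$,
by duality and the residue theorem. The value of $\Theta$ on the modification of $E_2$ along $\ell_2$ is
the determinant of $H^0(W)\to W_y/(E_1\otimes\ell_2\otimes E_3)$, and similarly for $E_3$. The
identifications of line bundles are unique up to constants. So we have to prove an identity on the
Lagrangian Grassmannian of $W_y$.

We may assume that $H^0(W)$ is the graph of a quadratic form $Q$ on $(E_2\otimes E_3)_y$, with respect
to a basis of $(E_1)_y$. Then the determinant is the discriminant of the binary form
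$\ell_3\mapsto Q(\ell_2\otimes\ell_3)$. Its $b$th power is $c\int Q(\ell_2\otimes\ell_3)^{p-1}\dd\ell_3$.
Both sides are therefore multiples of $\iint Q(\ell_2\otimes\ell_3)^{p-1}\dd\ell_2\,\dd\ell_3$ by nonzero
constants.
\end{proof}

Let $A$ and $B$ be line bundles, and put $M=\Omega BA^{-1}$. A class
$\xi\in H^1(AB^{-1}(-D))=H^0(M)^*$ defines an extension $0\to A\to E_\xi\to B\to0$, with lines transversal
to $A$. For $\xi=0$ it is $A\oplus B$, with the lines given by $B$. If $\psi$ is a section of $\LL$, then
$\psi(E_\xi)$ is a homogeneous polynomial in $\xi$. The numbers $\langle\psi(E_\xi),P\rangle$ play the role
of Fourier coefficients.

Take $E_1=E_\xi$, and put $F=E_2\otimes B\Lambda_3$ and $F'=E_3$. The intersection of $W$ with
$A\otimes E_2\otimes E_3$ is a Lagrangian subbundle, with quotient $\mathcal{H}om(F',F)$. If this quotient
has nonzero $H^1$, then $\Theta=0$. Otherwise $\Theta$ is the determinant of the connecting map
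$\Hom(F',F)\to\Hom(F',F)^*$, which is the polar form of $w\mapsto\xi(\det w)$. By Lemma \ref{gauss},
\begin{equation}\label{fourier}
  \langle\Theta(E_\xi,E_2,E_3)^b,P\rangle=c\,\kappa_P(F,F').
\end{equation}

\subsection{}
Fix $\Lambda$ of degree congruent to $g-1$ modulo $2$, and let $H=H_\Lambda$. For $E\in\B_\Omega$ we define
an endomorphism $\sK_E$ of $H$, with values in $\LL_E$, by
\[
  \sK_E\psi(F)=\tau\bigl(F'\mapsto\Theta(E,F,F'\otimes\Lambda^{-1})^b\,\psi(F')\bigr).
\]
Its trace $\Phi(E)=\Tr\sK_E$ is a section of $\LL$ on $\B_\Omega$.

\begin{prop}\label{Phinonzero}
We have $\Phi\neq0$.
\end{prop}

\begin{proof}
The trace is obtained by applying $\tau$ to the kernel on the diagonal $F'=F$. There the decomposition of
$F\otimes F^*$ into scalars and endomorphisms of trace zero induces a decomposition $W=W_1\oplus W_3$. The
summand $W_1\subset E$ is the sheaf of sections with values in the lines $E_x^1$. Accordingly,
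$\Theta=\theta(E)\,\Theta_3(E,F)$, and
\[
  \Phi(E)=\theta(E)^b\cdot\tau\bigl(\Theta_3(E,\cdot)^b\bigr).
\]
A general vector bundle $W_1$ with determinant $\omega_X$ has no cohomology. So $\theta\neq0$.

For the second factor, take $E=E_\xi$ with $B=N$ of large degree and $A=\Omega N^{-1}$. Then $W_3$ has a
Lagrangian subbundle with quotient $\ad F\otimes N$. So $\Theta_3$ is the discriminant of
$\phi\mapsto\xi(\det\phi)$ on $H^0(\ad F\otimes N)$. Lemmas \ref{gauss} and \ref{SW} give
\[
  \bigl\langle\tau(\Theta_3(E_\xi,\cdot)^b),P\bigr\rangle=c\int P(\varphi)\Ha(\varphi)\,\dd\varphi .
\]
By Corollary \ref{Hanonzero}, this is nonzero for some $P$. As $\B_\Omega$ is smooth and irreducible, the
product $\Phi$ is nonzero.
\end{proof}

\begin{prop}\label{Phizero}
If $\Psi_0\equiv0$ for all $N$ of large degree, then $\Phi=0$.
\end{prop}

\begin{proof}
Let $B=N$ have large degree, and $A=\Omega N^{-1}$. By \eqref{fourier} and the proof of Proposition
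\ref{geom}, we have $\langle\Phi(E_\xi),P\rangle=c\int P\,\Psi_0\,\dd f=0$ for all $P$. So
$\Phi(E_\xi)\equiv0$. The family of the $E_\xi$, with $B$ and $\xi$ varying, is smooth over $\B_\Omega$
because $H^1(BA^{-1})=0$. Hence $\Phi$ lies in $\mathfrak m^{[p]}$ at each of the split bundles $E_0$, in
every deformation of $E_0$.

We claim that $T_f\Phi=0$ for $f\in H^0(N^2)$, if $\deg N$ is large. Let $E\in\B_\Omega$ be general, and choose
a line subbundle $L\subset E$ containing all the lines $E_x^1$. Let $f$ have simple zeros $y_i\notin D$. Then
$T_f\Phi(E)$ is an integral over $\prod\PP(E_{y_i})$. The point $(L_{y_i})_i$ corresponds to an extension of
$A=(E/L)\otimes N^{-1}$ by $B=L\otimes N$. This extension splits, and its lines are given by $B$. So it is one
of the bundles $E_0$. The integrand lies in $\mathfrak m^{[p]}$ at this point, which proves the claim.

Suppose that $f$ has no zeros on $D$. By Lemma \ref{eichler} and self-adjointness, there are nonzero constants
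$c,c'$, depending on $f$ but not on $E$, such that
\begin{equation}\label{commute}
  \sK_ET_f=c\,T_f\sK_E,\qquad T_f\Phi(E)=c'\,\Tr(T_f\sK_E).
\end{equation}
Write $H=H_0\oplus H_1$, where $H_0$ is the generalized eigenspace for $h=0$ and $H_1$ is the sum of the
others. The $T_f$ of large degree span an ideal of the algebra of Hecke operators. This ideal kills $H_0$ and
contains the projection onto $H_1$. By \eqref{commute}, $\sK_E$ preserves both summands. By the claim, its
trace on $H_1$ is zero. If $D\neq\emptyset$, then $H_0=0$ by Lemma \ref{AL}, and we are done.

Assume that $D=\emptyset$, so that $g\geq2$. It remains to show that $\sK_E$ is nilpotent on $H_0$. Filter
$H_0$ by the number of operators $T_yT_{y'}$ needed to kill a vector. By \eqref{commute}, it suffices to show
that $\sK_E^2\psi=0$ whenever $T_yT_{y'}\psi=0$ for all $y,y'$. Put $\psi_1=\sK_E\psi$.

We expand in the second variable of $\Theta$. Choose general $A$ and $B$ with $AB=\Lambda$ and
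$\deg BA^{-1}=g-1$, and let $F_\xi$ be the corresponding extensions. Then $M$ is general of degree $3g-3$, and
$T_f\psi=0$ for all $f\in H^0(M)$. We claim that $\psi_1(F_\xi)\equiv0$. This is clear if
$\Theta(\cdot,F_\xi,\cdot)$ vanishes identically. Otherwise \eqref{fourier} shows that $\kappa_P$ is regular,
and that $\langle\psi_1(F_\xi),P\rangle=c\,\tau(\kappa_P\,\psi)$. If the general homomorphism $w$ has
determinant zero, then $\kappa_P=0$. If not, then for fixed target the pairs $(F',w)$ form a family of
dimension $\deg M+h^0(M)$. The fibers of $w\mapsto\det w\neq0$ have dimension at most $\deg M$. So the general
$\det w$ has simple zeros, and $w$ lies in $\Y$. Then Lemma \ref{kernel} gives $\tau(\kappa_P\,\psi)=0$. This
proves the claim.

For general $A$, the bundle $BA^{-1}$ has no cohomology. Therefore the spaces $\PP(H^1(AB^{-1}))$, for varying
general $A$, form a projective bundle which is \'etale over $\B^s$, up to a $\mu_2$-gerbe. We can compute
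$\tau$ by integrating first over its fibers. For any $\psi'\in H$ we have $\psi_1(F_\xi)\psi'(F_\xi)\equiv0$,
so this first integral vanishes. Hence $\tau(\psi_1\psi')=0$ for all $\psi'$, and $\sK_E\psi_1=0$.
\end{proof}

\subsection{}
We can now prove the results stated in the introduction.

\begin{thm}\label{main}
Let $(X,D)$ be a smooth marked curve of type $(g,r)$, with $2g-2+r>0$, over an algebraically closed field of
characteristic $p>2$. Then $(X,D)$ carries a nilpotent admissible indigenous bundle $\E$ such that $m(\E)$ is
prime to $p$.
\end{thm}

\begin{proof}
Otherwise Theorem \ref{TF} gives $\Psi_0\equiv0$ for all $N$ of large degree. This contradicts Propositions
\ref{Phinonzero} and \ref{Phizero}.
\end{proof}

\begin{cor}\label{three}
Every smooth marked curve with $2g-2+r>0$ over an algebraically closed field of characteristic three is
hyperbolically ordinary.
\end{cor}

\begin{proof}
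By Lemma \ref{power}, the bundle of Theorem \ref{main} has $m(\E)=1$.
\end{proof}

\end{document}
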